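# Transversals in Latin arrays with one extra symbol

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Latin array of order $n$ is an $n$ by $n$ grid of symbols with no repetition in any row or column. For large $n$, Montgomery proved that every such array has a transversal with $n-1$ cells, and that $250n$ different symbols force a transversal with $n$ cells. We show that $n+1$ symbols force a transversal with $n$ cells, apart from one known exception when $n+2$ is a power of 2. In particular, every large Latin square has a transversal with $n-1$ cells missing any prescribed row and any prescribed column.

With the same methods we prove Ryser's conjecture for all large Latin squares of odd order $n$ with at most $n^{4+c_0}$ cuboctahedra, where $c_0>0$ is an absolute constant.

## 1 Introduction

Transversals have been central to the theory of Latin squares since Euler's work on orthogonal squares. A *Latin array of order $n$* is an $n$ by $n$ grid of symbols in which no row or column repeats a symbol. It has at least $n$ symbols, and it is a *Latin square* if it has exactly $n$. A *transversal* is a set of cells with distinct rows, columns and symbols, and it is *full* if it has $n$ cells. The addition table of $\mathbb Z_n$ has no full transversal when $n$ is even. The main conjecture in the area says that nothing worse can happen.

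**Conjecture 1.1** (Ryser–Brualdi–Stein). *A Latin square of order $n$ always has a transversal with $n-1$ cells, and has a full transversal when $n$ is odd.*

Transversals with $n-\sqrt n$ cells were found by Brouwer, de Vries and Wieringa [6] and by Woolbright [18]. Hatami and Shor [8] reduced the number of missing cells to $O(\log^2n)$, and Keevash, Pokrovskiy, Sudakov and Yepremyan [11] to $O(\log n/\log\log n)$. Montgomery [15] then obtained $n-1$ cells for all large $n$.

A more general problem, raised by Akbari and Alipour [1], asks how many symbols force a full transversal in a Latin array. Bounds of the form $n^{2-\Omega(1)}$ were proved in [12, 16], the bound $O(n\log n/\log\log n)$ in [11], and the bound $250n$ in [15], where it is suggested that $n+1$ may be enough.

This needs one correction, due to a construction from [1]. For $k\ge3$, take the addition table of $\mathbb Z_2^k$ and delete the rows and columns indexed by $0$ and by one other element $w$. The result has order $n=2^k-2$ and $n+2$ symbols. It has no full transversal, as the two unused symbols would have to sum to zero. We call it an *Akbari–Alipour array*, as we do any array obtained from it by permuting rows, permuting columns and renaming symbols. Our main result is that there are no other large exceptions.

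**Theorem 1.2.** *For all sufficiently large $n$, every Latin array of order $n$ with more than $n$ symbols has a full transversal, unless it is an Akbari–Alipour array.*

Thus $250n$ can be replaced by $n+3$, which is optimal when $n+2$ is a power of 2, and by $n+1$ for all other large $n$. For subarrays of group tables, Theorem 1.2 was proved by Müyesser and Pokrovskiy [17] in their work on Snevily's conjecture.

Deleting a row and a column from a Latin square of order $n$ leaves an array of order $n-1$ with $n$ symbols. We therefore get the following strengthening of the main theorem of [15].

**Corollary 1.3.** *For all sufficiently large $n$, given any row and any column of a Latin square of order $n$, there is a transversal with $n-1$ cells which avoids both.*

By symmetry, any two of the missing row, column and symbol can be prescribed. One cannot prescribe all three, since in $\mathbb Z_n$ any two determine the third. That *one* can be prescribed was conjectured by Best, Pula and Wanless [4], and a proof for large $n$ is sketched in [15] (see also [5]).

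Our methods also give full transversals in some Latin squares. A *cuboctahedron* in $L$ is an ordered pair of quadruples $(r_1,r_2,c_1,c_2)$ and $(r'_1,r'_2,c'_1,c'_2)$, with repetitions allowed, such that $L(r_i,c_j)=L(r'_i,c'_j)$ for all $i,j$. Group tables have $n^5$ cuboctahedra, while almost all Latin squares have $(4+o(1))n^4$ [13].

**Theorem 1.4.** *There is $c_0>0$ such that, for all sufficiently large odd $n$, every Latin square of order $n$ with at most $n^{4+c_0}$ cuboctahedra has a full transversal.*

The closest earlier result is by Eberhard, Manners and Mrazović [7], who counted full transversals under a spectral quasirandomness condition, for $n$ of either parity. In Theorem 1.4 parity matters: the direct product of $\mathbb Z_2$ with a typical square of odd order has $O(n^4)$ cuboctahedra and no full transversal. We do not prove the odd case of Conjecture 1.1 in general.

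We build on ideas from [15, 17], as explained in Section 2, but do not use the main theorems of either paper. Section 3 states our technical theorem, which is proved in Sections 4–6. Theorems 1.2 and 1.4 are derived in Sections 7 and 8.

## 2 Exposition

We regard a Latin array as a 3-partite 3-uniform hypergraph $H$, with classes $R$, $C$, $S$ of rows, columns and symbols, and one edge for each cell. Two edges share at most one vertex, and every degree is at most $n$. Transversals are matchings in $H$.

### 2.1 Notation

A *line* is a row or column. A *triple* is a set with one vertex in each class, not necessarily an edge. We identify vertex sets with their indicator vectors, and write $|v|$ for the $\ell_1$-norm of an integer vector $v$.

A vector is *balanced* if it has the same sum on each class. A *difference* is a vector $x-x'$, where $x,x'$ are possibly equal vertices of one class. A *cell vector* is a vector which becomes balanced when a symbol is added, such as $r+c$ with $r\in R$ and $c\in C$. Indices of classes are taken modulo 3, and $n$ is always sufficiently large.

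### 2.2 Proof sketch

We work in an almost complete subhypergraph $G\subset H$. As is usual for divisibility obstacles to matchings (see [10]), we consider the lattice generated by the edges of $G$. We measure a vector by the number of signed edges needed to express it. The technical theorem finds a set, missing only three vertices, such that every nearby set has a perfect matching.

To prove it, we first use a cycle-counting argument of Janzer [9] to give every short vector its own small absorber. (A theorem from [9] is used for a related purpose in [5].) We combine these absorbers by distributive absorption [14], obtaining a pool of pairs which can be released at will. The pairs play the role of the zero-sum pairs in [17] and the identity-coloured edges in [15]. A gadget analogous to the addition structure of [15] uses them to reduce any small leftover to one triple.

With two or more spare symbols, we can choose the omitted symbols to make this triple short, except in an Akbari–Alipour array. With one spare symbol, the symbol we must omit may be forced, and may not exist in $G$. This is the main difficulty. We overcome it in Section 7.4 by using a polylogarithmic number of further edges of $H$, chosen with Hall's theorem and a growth argument for subset sums.

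## 3 Preliminaries

### 3.1 Quoted results and constants

We use Hall's theorem, the inequalities of Chernoff and McDiarmid, and the following four results.

**Theorem 3.1** ([16, Theorem 1.9]). *There is $\alpha\in(0,1]$ such that, for large $n$, a Latin array of order $n$ has a full transversal if at most $(1-n^{-\alpha})n$ symbols appear more than $(1-n^{-\alpha})n$ times.*

**Theorem 3.2** (from [16, Lemma 4.6]). *There is $\beta\in(0,1]$ such that the following holds for large $m$. Suppose a 3-partite 3-uniform hypergraph has classes of size $m$, all degrees $(1\pm m^{-1/3})m/2$, and no two edges sharing two vertices. Then it has a matching with at least $m-m^{1-\beta}$ edges.*

**Lemma 3.3** ([14]; see [15, Lemma 2.1]). *For large $b$, there is a bipartite graph with maximum degree at most 100 and classes $I$ and $J_1\cup J_2$, where $|I|=3b$ and $|J_1|=|J_2|=2b$, such that $I$ has a perfect matching to $J_1\cup J$ for every $J\subset J_2$ of size $b$.*

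**Theorem 3.4** (Kneser). *If $S_1,\dots,S_m$ are non-empty subsets of a finite abelian group and $S_1+\dots+S_m$ has trivial stabiliser, then $|S_1+\dots+S_m|\ge1+\sum_i(|S_i|-1)$.*

Throughout, let $\gamma=\min\{\alpha,\beta\}/200$ and
$$\varepsilon=n^{-\alpha},\quad q=n^{-4\gamma},\quad u=n^{1-3\gamma},\quad \eta=n^{-\gamma/5},\quad \delta=n^{-\gamma/10},\quad t=\lfloor n^{\gamma/25}\rfloor,\quad \lambda=\lceil\log_2n\rceil.$$
Note that $\varepsilon n$ and $qt^3n$ are $o(u)$, that $u=o(\eta n)$, that $t\eta=o(\delta)$, and that $t\delta=o(1)$. Call $H$ *tight* if more than $(1-\varepsilon)n$ symbols appear more than $(1-\varepsilon)n$ times.

### 3.2 The technical theorem

A *core* is a non-empty subhypergraph $G\subset H$ with minimum degree at least $(1-\eta)n$, whose classes $V_1\subset R$, $V_2\subset C$, $V_3\subset S$ each have size at most $n$. For $v\in\mathbb Z^{V(G)}$, let
$$\|v\|=\min\Big\{\sum_{e\in G}|\psi_e| \;:\; v=\sum_{e\in G}\psi_e e,\ \psi_e\in\mathbb Z\Big\},$$
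with $\min\emptyset=\infty$. Two vectors are *within $\rho$* if $\|v-w\|\le\rho$. A family is *$\rho$-separated* if no two members are within $\rho$.

A set $X\subset V(G)$ is *matchable* if $G[X]$ has a perfect matching. It is *flexible* if every $X'\subset V(G)$ within $t$ of $X$ is matchable.

A set $V'$ is *suitable for $W$* if it is balanced, $W\subset V'\subset V(G)$, and $|V(G)\setminus V'|\le n/100$. A *reservoir* is a set $W\subset V(G)$ with $|W|\le u$ such that every set suitable for $W$ becomes flexible when some triple is deleted.

**Theorem 3.5.** *If $H$ is tight, then it has a core in which, for every $Z\subset V(H)$ with $|Z|\le u/2$, there is a reservoir disjoint from $Z$.*

### 3.3 Translations

Let $G$ be a core. If $x$ and $z$ lie in an edge of $G$, write $\tau_x(z)$ for its third vertex. On each class not containing $x$, the map $\tau_x$ is injective and is undefined at no more than $\eta n$ vertices.

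**Lemma 3.6.**

(i) *For every balanced $v$ and every $i$, there is an injection $\theta$ into $V_i$, defined on all but at most $2\eta|v|n$ vertices of $V_i$, with $\|x+v-\theta(x)\|\le5|v|$.*

(ii) *For every cell vector $y$, there are at least $(1-5\eta|y|)n$ disjoint pairs $(r,c)\in V_1\times V_2$ with $r+c$ within $11|y|$ of $y$.*

*Proof.* (i) After adding or subtracting at most $|v|/3$ copies of an edge, $v$ is a sum of at most $|v|$ differences. A difference $x-x'$ in $V_i$ is within 2 of a difference $\tau_{x'}(z)-\tau_x(z)$ in another class, so we may take all the differences outside $V_i$. For such a difference and $z\in V_i$, the vector $z+x-x'$ is within 2 of $\tau_{x'}\tau_x(z)$. Compose these maps.

(ii) Fix $s\in V_3$, and let $\theta$ be given by (i) for $y+s$ and $V_1$. Take the pairs $(\theta(r),c)$ with $\{r,c,s\}\in G$. ∎

We call $\theta$ a *translation by $v$*. It shows in particular that every balanced $v$ with $|v|\le4$ is within 20 of a difference.

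Two distinct vertices of one class are *twins* if they are within $\lambda$. If $G$ has twins, then, as in the proof above, there are distinct $x,x'$ in $V_1$ or in $V_2$ which are within $\lambda+2$. Taking $\kappa=\tau_{x'}\tau_x$ gives the following.

- **A.** If $G$ has twins, there is an injection $\kappa$ into $V_3$, defined on all but $2\eta n$ vertices of $V_3$, such that $\kappa(s)\neq s$ and $\|\kappa(s)-s\|\le\lambda+4$.

### 3.4 An abelian labelling

**Lemma 3.7.** *There are a finite abelian group $A$ and a map $\varphi:V(G)\to A$, extended linearly to vectors, with the following properties.*

- **B1.** *$\varphi(e)=0$ for every $e\in G$.*
- **B2.** *For every $a\in A$ and every $i$, there is an injection $\theta$ into $V_i$, defined on all but $4\eta n$ vertices of $V_i$, with $\varphi(\theta(x))=\varphi(x)+a$.*
- **B3.** *If $v$ is a triple or a difference and $\varphi(v)=0$, there is a sequence $0=w_0,w_1,\dots,w_m,v$ in which the $w_j$ are differences and consecutive terms are within 140.*

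*Proof.* For differences $a,b$, choose a difference $a\oplus b$ within 20 of $a+b$, with $a\oplus0=a$. Form a graph on the differences by joining $a\oplus c$ to $b\oplus c$ whenever $\|a-b\|\le100$. Differences within 100 are adjacent, and adjacent differences are within 140.

Since $(a\oplus c)\oplus d$ is within 80 of $a\oplus(c\oplus d)$, the map $x\mapsto x\oplus d$ sends adjacent differences into one component. Also, $a\oplus b$ is within 40 of $b\oplus a$, and $a\oplus(-a)$ is within 20 of 0. Hence $\oplus$ makes the components into an abelian group $A$.

Fix an edge $\{o_1,o_2,o_3\}$ with $o_i\in V_i$. For $x\in V_i$, let $\varphi(x)$ be the component of $x-o_i$. If $v$ is a difference, then $\varphi(v)$ is the component of $v$. If $v$ is a triple, then $\varphi(v)$ is the component of a difference within 41 of $v$. This gives B1 and B3. For B2, translate by a difference in the component $a$. ∎

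If $G$ has no twins, then every $w_j$ in B3 is zero, so $\varphi$ is injective on each class. By B2, each $a\in A$ equals $\varphi(x-x')$ for at least $(1-5\eta)n$ pairs in $V_1^2$. Using Lemma 3.6 once more, we obtain the following.

- **B4.** If $G$ has no twins, then $\varphi$ is injective on each class, $|A|\le(1+6\eta)n$, and $\|v\|\le20$ for every balanced $v$ with $|v|\le4$ and $\varphi(v)=0$.

Call $\varphi$ *faithful* if $\|v\|\le t$ for every triple $v$ with $\varphi(v)=0$. A flexible set is matchable, so $\varphi$ vanishes on it. This gives our last property.

- **B5.** If $\varphi$ is faithful, $V'$ is suitable for a reservoir and $\varphi(V')=0$, then $V'$ is matchable.

## 4 Almost-full transversals

**Lemma 4.1.** *Let $G$ be a core, and let $V'\subset V(G)$ have $m\ge0.98n$ vertices in each class. Then $G[V']$ has a matching with at least $m-n^{1-\beta}$ edges.*

*Proof.* Every degree $d(v)$ in $G[V']$ is at least $m-\eta n-(n-m)\ge39m/40$. Let $B$ be the vertex-edge incidence matrix of $G[V']$, and let $J$ be the adjacency matrix of the complete tripartite graph on $V'$. Put $Q=BB^T/m$ and $Q_0=I+J/m$.

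Both matrices preserve the space of balanced real vectors. On this space, $Q_0^{-1}z=z-\frac23\bar z\mathbf 1$, where $\bar z$ is the mean of $z$. So $Q_0^{-1}$ has $\ell_\infty$-operator norm at most $5/3$. The matrix $Q_0-Q$ is non-negative with row sums $3(m-d(v))/m\le3/40$. Therefore
$$z\mapsto\tfrac13\mathbf 1+Q_0^{-1}(Q_0-Q)z$$
is a contraction with ratio at most $1/8$. Its fixed point satisfies $Qz=\mathbf 1$ and $|z_v-1/3|\le1/21$ for all $v$.

Keep each edge $e$ independently with probability $\frac12\sum_{v\in e}z_v$. Every expected degree is $m/2$, so Chernoff's bound and Theorem 3.2 finish the proof. ∎

## 5 Small absorbers

An *absorber* for a set $B$ is a set $Q$, disjoint from $B$, such that both $Q$ and $Q\cup B$ are matchable. In this section we prove the following.

**Lemma 5.1.** *If $H$ is tight, then it has a core $G$ in which every set $B$ with $\|B\|\le t^2$ has an absorber of size $O(t^2)$ avoiding any given set of at most $0.9u$ vertices.*

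Let $H_0$ be induced by $R$, $C$ and $\lceil(1-\varepsilon)n\rceil$ symbols which each appear more than $(1-\varepsilon)n$ times. It has at least $(1-2\varepsilon)n^2$ edges.

A *link* consists of an edge $\{x_1,x_2,x_3\}$, its *centre*, and three edges $\{x_i,a_i,b_i\}$, its *arms*. Here $x_i,a_i,b_i$ lie in classes $i,i+1,i+2$ respectively. The triples $\{a_1,a_2,a_3\}$ and $\{b_1,b_2,b_3\}$ are its left and right *ends*.

A link is determined by its two ends, and also by either end and its centre. So a given left (or right) end belongs to at most $n^2$ links. At most $2n$ of these contain a given vertex in their centre or their other end.

The next proof follows Janzer's method [9] for counting degenerate cycles. Let $k=\lceil4/\gamma\rceil$.

**Lemma 5.2.** *Let $\mathcal L$ be a set of at least $n^{5-\gamma}$ links of $H_0$, and for each $\zeta\in\mathcal L$ let $Z_\zeta$ be a set of at most $u$ vertices. Then there are triples $T_0,\dots,T_{2k}=T_0$ and links $\zeta_j\in\mathcal L$ with ends $T_{j-1},T_j$ such that the $2k$ ends and $2k$ centres are pairwise disjoint, and each $Z_{\zeta_j}$ avoids all of them except possibly the ends and centre of $\zeta_j$.*

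*Proof.* View $\mathcal L$ as a bipartite graph between left and right ends, with at most $2n^3$ vertices. Let $P$ be its adjacency matrix divided by $n^2$, and let $h_j=\operatorname{tr}P^{2j}$. The largest eigenvalue of $P$ is at least $n^{-\gamma}$, so $h_k\ge n^{-2\gamma k}$. By Hölder's inequality,
$$h_{k-1}\le(2n^3)^{1/k}h_k^{1-1/k}\le2n^{11\gamma/4}h_k.$$

Give each closed walk $T_0\dots T_{2k}$ weight $n^{-4k}$, so that the total weight is $h_k$. Call the walk *faulty* if $T_1$ or the centre of its first link meets an end, the centre or the set $Z_\zeta$ of one of its last $k$ links $\zeta$.

Given the last $k$ links, there are at most $2ku$ vertices to avoid. So at most $\xi n^2$ choices of $T_1$ make the walk faulty, where $\xi=4kn^{-3\gamma}$. By two applications of Cauchy–Schwarz, the faulty walks have total weight at most
$$\sum_{T_0,T_k}P^k(T_k,T_0)\Big(\xi\sum_{T_1}P(T_0,T_1)P^{k-1}(T_1,T_k)^2\Big)^{1/2}\le(\xi h_kh_{k-1})^{1/2}=o(h_k).$$

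Hence some closed walk has no faulty rotation or reflection. Take any link $\zeta$ of this walk, and any end or centre of the walk other than those of $\zeta$. Some rotation or reflection makes the latter $T_1$ or the first centre, while placing $\zeta$ among the last $k$ links. The required disjointness follows. ∎

*Proof of Lemma 5.1.* Call a link of a subhypergraph $G\subset H_0$ *robust in $G$* if its ends are disjoint and their union has, in $G$, an absorber of size at most $12k$ avoiding any given set of at most $u$ vertices. Start with $G=H_0$ and apply the following rules for as long as possible.

1. Delete a vertex of degree less than $(1-\eta)n$.
2. Delete an edge which is the centre of more than $n^{3-\gamma/2}$ links of $G$ that are not robust in $G$. Record these links, each with a set $Z_\zeta$ witnessing its failure (empty if its ends meet).

Suppose Rule 2 is used at least $n^{2-\gamma/2}$ times. Apply Lemma 5.2 to the recorded links, labelling the cycle so that $\zeta_1$ was recorded first. All the links of the cycle were present at that time.

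Let $Q$ be the union of $T_2,\dots,T_{2k-1}$ and the centres of $\zeta_2,\dots,\zeta_{2k}$. Among these links, the arms of those with odd index and the centres of those with even index match $Q$. The opposite choice matches $Q\cup T_0\cup T_1$. As $Q$ avoids $Z_{\zeta_1}$, this is a contradiction.

Now let $H_1$ be $H_0$ without the edges deleted by Rule 2. It has at least $n^2-3n^{2-\gamma/2}$ edges. So at most $18n^{1-\gamma/2}/\eta<\eta n/4$ of its vertices have degree below $(1-\eta/2)n$. Deleting a vertex lowers each other degree by at most one, so Rule 1 never deletes any other vertex. The final hypergraph $G$ is therefore a core.

Let $\|B\|\le t^2$ and $|Z|\le0.9u$. Write $B$ as a sum of at most $t^2$ edges with signs $\pm1$, listed with multiplicity. At each vertex $v$, pair the negative edges through $v$ with positive edges through $v$. One positive edge is left unpaired if $v\in B$, and none otherwise. For each pair and each unpaired edge at $v$, independently choose a uniformly random edge $f\ni v$ of $G$, and call $f-v$ a *tip*.

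Each listed edge is now the centre of a link with three independent random arms. With probability $1-O(t^2n^{-\gamma/2})$, all these links are robust, and the tips are disjoint from each other and from $B\cup Z$. Fix such an outcome. For each link, choose an absorber for the union of its three tips, keeping these absorbers disjoint from each other, the tips and $B\cup Z$.

Let $Q$ be the union of these absorbers and the tips. To match $Q$, let the absorbers of the positive edges take all the tips. To match $Q\cup B$, let the absorbers of the negative edges take their tips. Each $v\in B$ then forms an edge with its one remaining tip. ∎

## 6 Absorption structure

Fix the core $G$ from Lemma 5.1.

**Lemma 6.1.** *Let $2\le\ell\le n^{1-100\gamma}$ and $|Z|\le2u/3$. There is a set $W\subset V(G)\setminus Z$ of size $O(qt^2n)$ such that the following hold for every balanced $Y\subset V(G)\setminus W$ with $|Y|\le3\ell$.*

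- **C1.** *$W\cup Y$ is matchable after the deletion of some triple.*
- **C2.** *If $\ell=4t$ and $\|Y\|\le4t$, then $W\cup Y$ is matchable.*

### 6.1 Proof of Lemma 6.1: clusters and reducers

We first group the symbols by the standard ball-growing argument (see [2]). Among the remaining symbols, initially all of $V_3$, choose a ball of radius $400tj$ with $0\le j\le\lambda$ whose size at most doubles when its radius increases by $400t$. Keep this ball, remove the larger one from the remaining symbols, and repeat.

The union $V_3^*$ of the kept balls contains at least half of $V_3$. The $200t$-neighbourhoods of these balls in $V_3$ are disjoint and have diameter less than $t^2$. We call these neighbourhoods *clusters*.

Fix an edge $e_0=\{o_1,o_2,o_3\}$ of $G$ avoiding $Z$, with $o_i\in V_i$. A *block of type $i$* is a pair $e-o_i$ with $o_i\in e\in G$. Given disjoint triples $x,x'\subset V(G)\setminus e_0$, a *reducer* for them consists of:

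- 21 disjoint blocks avoiding $x\cup x'$, seven of each type;
- an *output* triple $\{r,c,s\}$ in their union, with $s\in V_3^*$, such that the rest of their union together with $x\cup x'$ is matchable;
- a symbol $s'$ with $\{r,c,s'\}\in G$, which either equals $s$ or lies outside the blocks.

**Claim 1.** *Given $x,x'$ and a set $Z'\supset x\cup x'$ of at most $n/1000$ vertices, there is a reducer whose blocks and symbol $s'$ avoid $Z'$.*

*Proof.* Write $x=\{x_1,x_2,x_3\}$ with $x_i\in V_i$. Choose a uniformly random edge $f_i\ni x_i$, and take the blocks of type $i$ through its two other vertices. Let $a_i\in V_{i+1}$ and $b_i\in V_{i+2}$ be the other vertices of these blocks. The two blocks are disjoint because $x_i\ne o_i$. Define $f'_i,a'_i,b'_i$ from $x'$ in the same way, making all six choices independently.

To *merge* a vertex $b$ into a vertex $a$ of another class, take the edge $\{a,b,z\}$. Then take the block through $z$ whose other vertex is in the class of $a$, and replace $a$ by that vertex. The type of this block is the class of $b$.

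For each $i$, merge $b_{i+1}$, then $a'_{i+1}$, then $b'_i$ into $a_i$. Call the results $c,s,r$ for $i=1,2,3$ respectively, and let $s'=\tau_r(c)$. We have used seven blocks of each type. Our 15 edges cover $x\cup x'$ and all the block vertices except $r,c,s$.

The blocks taken at the start depend on one random edge each. The successive merges into $a_i$ depend on
$$\{f_i,f_{i+1}\},\qquad\{f_i,f_{i+1},f'_{i+1}\},\qquad\{f_i,f_{i+1},f'_{i+1},f'_i\}.$$
These 15 sets of random edges are distinct. Each block vertex is an injective partial function of each edge in its set, when the other edges are fixed. Hence some step is undefined with probability $O(\eta)$, and two block vertices coincide with probability $O(1/n)$.

Similarly, $s'$ is injective in each of $f'_2$ and $f'_3$. The only block symbol depending on both is $s$. So $s'$ coincides with a block vertex other than $s$ with probability $O(1/n)$.

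Finally, $s\notin V_3^*$ with probability at most $0.51$, and one of the 43 vertices lies in $Z'$ with probability at most $0.05$. So some outcome is a reducer as required. ∎

For each $x,x'$, use Claim 1 to fix $\lfloor n/10^5\rfloor$ pairwise disjoint reducers avoiding $Z\cup e_0$.

An *item* is a block or a single symbol of $G$ which avoids $Z\cup e_0$. Select each item independently with probability $q$, and *retain* the selected items which meet no other selected item. A fixed reducer is *available* if its blocks are retained and either $s'=s$ or $\{s'\}$ is retained. This has probability at least $q^{22}/2$.

There are at most $4n$ items, and each affects at most five of the reducers for $x,x'$. As $q^{44}n\ge n^{0.1}$, McDiarmid's inequality and a union bound give an outcome in which at most $5qn$ items are retained and every $x,x'$ has at least $q^{22}n/10^6>21\ell$ available reducers. Call the retained blocks the *pool*, and let $D$ be the set of retained single symbols.

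### 6.2 Proof of Lemma 6.1: constructing and using $W$

Put $e_0$, the pool and $D$ into $W$. Add the following sets, each chosen disjoint from $Z$ and from everything before it.

**Padding.** Add $\ell$ edges of $G$.

**Templates.** For each $i$, let $b$ be the number of pool blocks of type $i$, so that $b$ is large and $b\ge7\ell$. Take the graph from Lemma 3.3. Assign these pool blocks to $b$ vertices of $J_2$. Add new blocks of type $i$ for $7(\ell-1)$ further vertices of $J_2$ and for all of $J_1$.

For each $x\in I$, add a set $P_x$ of four vertices within 3 of $o_i$. To find one, take an edge $\{o_i,z,z'\}$ and two disjoint further edges $f\ni z$ and $f'\ni z'$, and let $P_x=f+f'-z-z'$. Whenever $x$ is adjacent to a vertex with an assigned block $B$, *mark* the set $P_x\cup B$. It has norm at most 4.

**Exchanges.** For each $\sigma\in D$, add a pair $P_\sigma$ with $P_\sigma\cup\{\sigma\}\in G$. In each cluster $K$ meeting $D$, choose $\sigma_K\in D\cap K$. Mark $P_\sigma\cup\{\sigma_K\}$ for every $\sigma\in D\cap K$. Mark $P_{\sigma_K}\cup\{s\}$ for every $s\in K$ lying in a pool block. These sets have norm at most $t^2$.

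**Absorbers.** Using Lemma 5.1, add an absorber for each of the $O(qn)$ marked sets.

Then $|W|=O(qt^2n)$. Because of the absorbers, we may use marked sets as if they were edges when matching the remaining vertices.

Given $Y$, partition it into triples and add padding edges until there are exactly $\ell$ triples. Repeatedly replace two triples by the output of an available reducer whose blocks are still unused. This is possible since fewer than $21\ell$ blocks are ever used, and each excludes at most one reducer. We finish with one triple $\{r,c,s\}$, having used exactly $7(\ell-1)$ pool blocks of each type.

By Lemma 3.3, the unused blocks and the sets $P_x$ can be partitioned into marked sets. Together with $e_0$, the unused padding edges and the edges $P_\sigma\cup\{\sigma\}$, this proves C1.

For C2, note that the 21 blocks of a reducer sum to 21 edges minus $7e_0$. So each reducer changes the sum of the current triples by a vector of norm at most $28+15$. Hence $\|r+c+s\|\le4t+44\ell=180t$, and the symbol $s'$ of the last reducer is within $200t$ of $s$.

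Use the edge $\{r,c,s'\}$. If $s'=s$, we are done. Otherwise $s'\in D$, and $s,s'$ lie in one cluster $K$ because $s\in V_3^*$. Match $P_{\sigma_K}$ with $s$ and, if $s'\ne\sigma_K$, match $P_{s'}$ with $\sigma_K$. Both sets are marked, so C2 holds. ∎

### 6.3 Proof of Theorem 3.5

Apply Lemma 6.1 repeatedly to find disjoint sets $W_0,W_1,\dots,W_{3t+1}$ avoiding $Z$. Take $\ell=\lfloor n^{1-100\gamma}\rfloor$ for $W_0$ and $\ell=4t$ for the others. Their union $W$ has size $O(qt^3n)=o(u)$. Taking $Y=\emptyset$ shows that $W_0$ is balanced and the other $W_i$ are matchable.

Let $V'$ be suitable for $W$. Apply Lemma 4.1 to $V'\setminus W$, and then C1 for $W_0$ to the uncovered vertices. This gives a matching $M$ which covers all of $V'$ except a triple, and which contains a perfect matching of $W_i$ for each $i\ge1$. We show that $X=V(M)$ is flexible.

Let $X'\subset V(G)$ be within $t$ of $X$. Delete from $M$ the at most $3t$ edges meeting $X\setminus X'$, and let $Y$ be the set of vertices of $X'$ now uncovered. Then $\|Y\|\le4t$, so $Y$ is balanced and $|Y|\le12t$. Some $W_i$ with $i\ge1$ has lost no edge. By C2, its matching can be replaced by a perfect matching of $W_i\cup Y$. Thus $X'$ is matchable. ∎

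## 7 Derivation of Theorem 1.2 from the technical theorem

Suppose $H$ has more than $n$ symbols and no full transversal. By Theorem 3.1, $H$ is tight. Take $G$ from Theorem 3.5, and $A,\varphi$ from Lemma 3.7.

### 7.1 Rare symbols and covers

A symbol is *frequent* if it appears at least $\delta n$ times. Other symbols, and their edges, are *rare*. Suppose there are $n-d$ frequent symbols. By tightness, at most $2\varepsilon n^2$ edges have a symbol appearing at most $(1-\varepsilon)n$ times, and so $-\eta n\le d\le\varepsilon n$.

A line is *poor* if more than half of its edges are rare. There are at most $8\varepsilon n$ poor lines. Let $\nu$ be the maximum size of a matching of rare edges. The next count is a version of [15, Proposition 3.14].

**Claim 2.** *If $\nu\le d+2$, then $-2\le d\le2$ and $\nu\ge d+1$.*

*Proof.* This is immediate if $d\le0$, since there is a rare symbol when $d=0$. So let $d\ge1$, and let $N$ be a maximum rare matching.

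Every line has at least $d$ rare edges. A rare edge with neither line in $N$ must use a symbol of $N$. Hence at least $2(n-\nu)d-2\nu\delta n$ rare edges have exactly one line in $N$.

No edge of $N$ has $\nu+2$ of these at each of its two lines, as it could then be replaced by two edges. So there are at most $\nu(n+\nu+1)$ of them. It follows that $\nu\ge1.9d$, which gives the claim. ∎

We now choose a rare matching $N_0$ with at most $10\varepsilon n$ edges which covers all the poor lines. Write $j=|N_0|-d$.

If $\nu\ge d+3$, take $\max\{d+3,0\}$ disjoint rare edges and extend them greedily to cover the poor lines. Otherwise $\nu\le4$, and every maximum rare matching covers all the poor lines. Take one, and delete one of its edges if $\nu=d+2>0$ and there is no poor line. One of the following now holds.

- **D1.** $j\ge3$.
- **D2.** $j=2$, there is a poor line, and $N_0$ is a maximum rare matching.
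- **D3.** $j=2$, and there are exactly $n+2$ symbols, all frequent.
- **D4.** $j=1$, and any set of rare edges with distinct rows and distinct columns has size at most $5\delta n$.

The bound in D4 holds because every rare edge meets a fixed rare matching with at most four edges.

The lines and frequent symbols outside $G$ are *outer* vertices. There are at most $4\eta n$ of them. A *spoke* of an outer vertex is an edge through it whose other two vertices lie in $G$. Each outer symbol has at least $\delta n-2\eta n$ spokes, and each outer line that is not poor has at least $n/2-3\eta n$. We can therefore greedily give such vertices disjoint spokes avoiding any $O(\eta n)$ given vertices of $G$.

A *cover* is a matching $N$ which covers all the outer vertices, and consists of $N_0$ and at most $4\eta n+1$ edges with frequent symbols. The set $U(N)=V(G)\setminus V(N)$ has equally many rows and columns, and $j$ more symbols than rows. As $H$ has no full transversal, deleting $j$ symbols from $U(N)$ never leaves a matchable set.

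### 7.2 At least two spare symbols

Let $j\ge2$. Let $W$ be any reservoir and $N$ any cover avoiding $W$. Such a pair exists, by Theorem 3.5 with $Z=V(N_0)$.

Suppose first that $G$ has twins. Delete $j-2$ symbols outside $W$ from $U(N)$ to get $U$. Deleting two more such symbols and a suitable triple gives a flexible set $X$.

Choose $x_i\in V_i$ for each $i$. Let $w=x_3-x_1-x_2$, and let $\iota=\tau_{x_2}\tau_{x_3}\tau_{x_1}$ on $V_3$. Then $s+\iota(s)$ is within 3 of $w$. If $\theta$ is a translation of $V_3$ by the balanced vector $U-X-w$, then $s+\theta\iota(s)$ is within 43 of $U-X$.

With $\kappa$ as in A, choose $s$ so that $s$, $\theta\iota(s)$ and $\kappa\theta\iota(s)$ all exist and lie in $U$. One of the last two differs from $s$. Deleting it and $s$ from $U$ leaves a set within $t$ of $X$, a contradiction.

So $G$ has no twins, and B4 and B5 apply. The labels of the symbols in $U(N)\setminus W$ miss only $O(\eta n)$ elements of $A$. Hence any $b\in A$ is the sum of the labels of two distinct such symbols, avoiding any $O(\eta n)$ given ones, unless $2a=b$ for more than half of all $a\in A$. The solutions of $2a=b$ form a coset, so in that case $2A=0$ and $b=0$.

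If $j\ge3$, we can first delete $j-2$ symbols so that the remaining sum $b$ is non-zero. Then B5 gives a contradiction. We have proved the following.

- **E.** We have $j=2$ and $2A=0$, and $\varphi(U(N))=0$ for every cover $N$ which avoids some reservoir.

Suppose D2 holds. The edge of $N_0$ on a poor line can be replaced by either of two rare edges on that line whose other lines lie in $G$. Both results are maximum rare matchings, so both are valid choices of $N_0$. Take a reservoir avoiding both, and extend both to covers by the same spokes. By B4, these covers have different values of $\varphi(U(N))$, contradicting E.

So D3 holds. Let $e,e'$ be two spokes of an outer vertex $v$. Extending them to covers in the same way, E gives $\varphi(e-v)=\varphi(e'-v)$. We may thus extend $\varphi$ to $V(H)$ so that it vanishes on every spoke.

Any edge $e\in H$ can be extended by spokes to a cover avoiding a reservoir. So E gives $\varphi(e)=\varphi(V(H))$. Taking $e\in G$ shows that $\varphi$ vanishes on $V(H)$, and hence on every edge of $H$.

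For any two rows, there is a column in which both have symbols from $V_3$. So $\varphi$ is injective on $R$, and likewise on $C$. Since $n>|A|/2$, we have $\varphi(S)=\varphi(R)+\varphi(C)=A$ as sets.

Suppose two symbols have the same label. Take a reservoir avoiding them, and cover all the other outer vertices by spokes avoiding them and the reservoir. Once the two symbols are deleted, B5 matches the remaining vertices, a contradiction.

Thus $\varphi$ is a bijection from $S$ to $A$, and $|A|=n+2$. The rows miss two labels $a,a'$ and the columns miss two labels $b,b'$. As the labels of $V(H)$ sum to zero, $a+a'=b+b'$. Adding $a$, $b$ and $a+b$ to the row, column and symbol labels shows that $H$ is an Akbari–Alipour array.

### 7.3 One spare symbol: wild lines

It remains to show that D4 is impossible. Fix a reservoir, and a cover $N$ avoiding it which consists of $N_0$ and spokes. Let $U=U(N)$. Deleting a symbol and a triple from $U$ gives a flexible set $X$.

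For each outer line $v$ not covered by $N_0$, let $e_v$ be its spoke in $N$, and let $E_v$ be the set of its spokes $e$ with $e-v\subset U$. Then $|E_v|\ge n/3$. Call $v$ *wild* if no $t$ of the pairs $e-v$, $e\in E_v$, are pairwise within $\lambda$.

**Claim 3.** *No line is wild.*

*Proof.* Suppose, by symmetry, that $v$ is a wild row.

First let $G$ have twins. For $e\in E_v$, consider the cell vector $y_e=X-U+e-e_v$, which has $|y_e|\le8$. By Lemma 3.6, at least $n/2$ pairs $r+c$ are within 88 of $y_e$. As $v$ is wild, each pair arises from fewer than $t$ edges $e$. So at least $n^2/6t$ different pairs arise.

All but $O(\eta n^2)$ pairs lie in an edge $\{r,c,s\}\in G$ with $s,\kappa(s)\in U$. Hence $\|y_e+s\|\le89$ for some $e$ and some such $s$. Choose $\sigma\in\{s,\kappa(s)\}$ outside $e$. Replacing $e_v$ by $e$ and deleting $\sigma$ leaves the set $X-y_e-\sigma$. This is within $t$ of $X$, a contradiction.

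Now let $G$ have no twins. By B4, each value of $\varphi(e-v)$ occurs fewer than $t$ times on $E_v$. So there are at least $n/4t$ edges $\{v,c,s\}\in E_v$ for which the values $-\varphi(c+s)$ are the labels of distinct rows $r\in U$.

For each of these, let $f$ be the edge of $H$ through $r$ and $c$. Its symbol is not $s$, since $r\ne v$. The edges $f$ have distinct rows, distinct columns, and distinct values $\varphi(r+c)=-\varphi(s)$. By D4, at least $n/5t$ of them have frequent symbols.

If one of these edges $f$ has its symbol in $V_3$, then $\varphi(f)\ne0$, and we set $P_1=\emptyset$ and $P_2=\{f\}$. Otherwise two of them, $f$ and $f'$, have the same outer symbol, and we set $P_1=\{f\}$ and $P_2=\{f'\}$.

Take a new reservoir $W'$ avoiding $N_0\cup P_1\cup P_2$. Choose a matching $N'$ of spokes, avoiding $W'$ and these edges, so that each $N_i=N_0\cup P_i\cup N'$ covers all the outer vertices except $v$. The values $a_i=\varphi(V(G)\setminus V(N_i))$, $i=1,2$, are different.

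Let $Q=W'\cup V(N_1)\cup V(N_2)$. For all but $O(t\eta n)$ edges $e\in E_v$, the edge $e$ avoids $Q$ and there are $\sigma_1,\sigma_2\in V_3\setminus Q$ with $\varphi(\sigma_i)=a_i-\varphi(e-v)$. Since $\sigma_1\ne\sigma_2$, some $\sigma_i$ lies outside $e$. Then $U(N_i\cup\{e\})-\sigma_i$ is matchable by B5, a contradiction. ∎

### 7.4 One spare symbol: moves

By Claim 3, each outer line $v$ not covered by $N_0$ has $t$ spokes in $E_v$ whose pairs are pairwise within $\lambda$. Call them *backups*, and fix one of them, $e_v^*$. For each frequent symbol $s$, define the cell vector
$$p_s=\begin{cases}-s&\text{if }s\in U,\\ e-s&\text{if $s$ is outer, with spoke }e\in N,\\ x-(e_v^*-v)&\text{if $s$ lies in the spoke $e_v=\{v,x,s\}$ of an outer line $v$.}\end{cases}$$
This records the change to $U$ when $s$ is taken for another purpose.

A *move* is an edge $f=\{r,c,s\}$ of $H$ with $r,c\in U$ and $s$ frequent. Put $\pi(f)=r+c$ and $g(f)=\pi(f)-p_s$. For a matching $M$ of moves, put
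$$g(M)=\sum_{f\in M}g(f),\qquad y(M)=X-U+g(M).$$
Then $y(M)$ is a cell vector with $|y(M)|\le4+5|M|$.

**Claim 4.** *There is no matching $M$ of at most $\lambda^{11}$ moves containing a move $f$ with $\|y(M)-\pi(f)\|\le\lambda^{12}$.*

*Proof.* Suppose there is. Remove from $N$ each spoke containing a symbol of $M$, and add $M\setminus\{f\}$. Give each outer line which has lost its spoke a backup, keeping these disjoint from each other and from $M$. The new matching covers all the outer lines.

Let $X'$ be the set of uncovered vertices of $G$ other than the symbol of $f$. By the definition of $p_s$, the vector $X'-X$ is within $\lambda|M|$ of $\pi(f)-y(M)$. So $X'$ is matchable, which gives a full transversal. ∎

We will contradict Claim 4. By Lemma 3.6 and D4, for each cell vector $y$ with $|y|\le t$ we can fix a set $\mathcal M(y)$ of at least $(1-6\delta)n$ moves, with distinct rows and distinct columns, such that
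$$\|y-\pi(f)\|\le11|y|\quad\text{for all }f\in\mathcal M(y).\tag{1}$$
We first show that $g(M)$ can take many well separated values. Let $m=\lambda^4$.

**Claim 5.** *For every set $Z$ of at most $\lambda^3$ vertices, there are matchings $F_1,\dots,F_m$ avoiding $Z$, each of at most $m$ moves, such that $g(F_1),\dots,g(F_m)$ are $\lambda^5$-separated.*

*Proof.* Let $T=\lambda^{10}$ and $\rho=\lambda^{11}$. We construct disjoint moves $f_1,\dots,f_T$ and matchings of moves $M_1,\dots,M_T$ such that, for each $i$:

- $M_i$ uses only symbols of $f_1,\dots,f_{i-1}$;
- $f_i\in\mathcal M(y(M_i))$, and $f_i$ is disjoint from $M_1,\dots,M_i$.

Suppose step $i$ is impossible. Let $Q$ be the set of symbols of $f_1,\dots,f_{i-1}$, and let $\mathcal E$ be the family of all matchings of moves with symbols in $Q$. For each $E\in\mathcal E$, all but at most $4T^2$ moves of $\mathcal M(y(E))$ have their symbol in $Q$.

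Choose a maximal $\mathcal E'\subset\mathcal E$ whose vectors $y(E)$ are $2\rho$-separated. By (1), the corresponding sets $\mathcal M(y(E))$ are disjoint. Join $E\in\mathcal E'$ to $s\in Q$ if at least $\delta n$ moves of $\mathcal M(y(E))$ use $s$.

Any $h\le T$ members of $\mathcal E'$ provide at least $h(1-7\delta-T\delta)n>(h-1)n$ moves whose symbols are among their neighbours. They therefore have at least $h$ neighbours. Since $|Q|<T$, it follows that $|\mathcal E'|<T$ and that Hall's condition holds.

Assign distinct neighbours to the members of $\mathcal E'$ and choose moves greedily. This gives $M\in\mathcal E$ containing a move from $\mathcal M(y(E))$ for every $E\in\mathcal E'$. By maximality, $y(M)$ is within $2\rho$ of one of these $y(E)$. It is thus within $3\rho$ of $\pi(f)$ for some $f\in M$, contradicting Claim 4. So the construction succeeds.

At least $T/2$ of the moves $f_i$ avoid $Z$. If $m$ of these have $\lambda^5$-separated values $g(f_i)$, we are done. Otherwise $m$ of them, with indices $i_1<\dots<i_m$, have values within $\lambda^5$ of one vector. Let $F_h=\{f_{i_1},\dots,f_{i_h}\}$.

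Suppose $g(F_h)$ and $g(F_{h'})$ are within $\lambda^5$ for some $h<h'$. Then $\|g(F_{h'-h})\|\le(2m+1)\lambda^5$. So the matching $M_{i_1}\cup F_{h'-h}$ and its move $f_{i_1}$ contradict Claim 4. ∎

We next build a matching in which the effect of any further move can be cancelled. Let $K=3\lambda$. Choose vertex-disjoint matchings $B_1,\dots,B_K$ of at most $4\lambda$ moves each, with maximum total size, subject to the following condition: each $B_h$ has a family $\mathcal F_h$ of at least $(3/2)^{|B_h|}$ subsets whose $g$-values are $\lambda^2$-separated.

By (1), the sets $\mathcal M(y(P))$, $P\in\mathcal F_h$, are disjoint. Hence $|\mathcal F_h|\le2n$, and so $|B_h|<4\lambda$. Let $Z=\bigcup_hV(B_h)$, and note that $|Z|\le\lambda^3$.

Let $f$ be a move avoiding $Z$, and fix a sign. Say that $P\in\mathcal F_h$ *cancels* $\pm f$ if some $P'\in\mathcal F_h$ satisfies
$$\|g(P')-g(P)\pm g(f)\|\le\lambda^2.$$
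At least half of the members of $\mathcal F_h$ do so, as otherwise we could add $f$ to $B_h$. Indeed, for the plus sign, the new family would consist of all the sets $P'\cup\{f\}$ and the non-cancelling sets $P$. For the minus sign, it would consist of $\mathcal F_h$ and the sets $P\cup\{f\}$ with $P$ non-cancelling.

Choose $P_h\in\mathcal F_h$ independently and uniformly at random. Since $2n^2(K+1)2^{-K}<1$, we can fix an outcome in which each signed move avoiding $Z$ is cancelled by $P_h$ for at least two values of $h$. Let $P=\bigcup_hP_h$.

Take $F_1,\dots,F_m$ from Claim 5, and let $y_i=y(P\cup F_i)$. As $|y_i|\le6m$, the sets $\mathcal M(y_i)$ are disjoint by (1). Each $\mathcal M(y_i)$ has at least $n/2$ moves whose row and column avoid $Z\cup V(F_i)$. Since $mn/2>|Z|n$, one such move $f\in\mathcal M(y_i)$ also has its symbol outside $Z$.

Add $f$ to $P\cup F_i$. If some $f'\in F_i$ has the same symbol as $f$, remove $f'$. Cancel $+f$ by replacing one $P_h$ with the corresponding $P'$, and cancel $-f'$, if necessary, using a different $h$. The result is a matching $M\ni f$ with $y(M)$ within $2\lambda^2$ of $y_i$. By (1), this contradicts Claim 4.

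Thus D4 is impossible, and Theorem 1.2 is proved. ∎

## 8 Derivation of Theorem 1.4 from the technical theorem

The parity of $n$ enters only through the following lemma.

**Lemma 8.1.** *Let $H$ be a Latin square of large odd order $n$, and let $A$ be an abelian group with $|A|\le K\le n^{1/100}$. Suppose $\varphi:V(H)\to A$ takes every value at least $n/2K$ times on each class. Then some matching $M$ with at most $2K$ edges has $\varphi(V(M))=\varphi(V(H))$.*

*Proof.* Call $a\in A$ *common* if at least $6K$ disjoint edges have value $a$. Let $B$ be the subgroup generated by the common values. Taking a maximal matching for each other value gives a set $Z$ of at most $18K^2$ vertices such that every edge avoiding $Z$ has a common value.

For $v\in Z$, let $S_v$ consist of $0$ and the values taken by at least $n^{1/3}$ edges through $v$. Let $\Sigma=B+\sum_{v\in Z}S_v$.

Every element of $\sum_vS_v$ is the value of a greedily chosen matching. By removing zero-sum subfamilies, we may assume this matching has fewer than $|A|$ edges. Every element of $B$ is a sum of fewer than $|A|$ common values, which can then be added greedily. So it suffices to show that $\varphi(V(H))\in\Sigma$.

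Pass to the quotient by the stabiliser of $\Sigma$, keeping the notation $A$, $\varphi$, $S_v$. Now every edge avoiding $Z$ has value 0, and any value taken by at least $\sqrt n$ edges through $v\in Z$ lies in $S_v$. By Theorem 3.4,
$$\sum_{v\in Z}(|S_v|-1)<|A|.\tag{2}$$

Let $m=n/|A|$. Let $z_i$ be the number of vertices of $Z$ in class $i$, and let $\mu_i(a)$ count the vertices of class $i$ outside $Z$ with label $a$. A row outside $Z$ with label $-b-b'$ shows that $|\mu_2(b)-\mu_3(b')|\le|Z|$. By symmetry, $\mu_i(a)=m+O(K^2)$ for all $i$ and $a$.

Put $n'=n-z_2-z_3$. The number of column-symbol pairs outside $Z$ whose labels sum to $-a$ is then
$$(n-z_2)(n-z_3)/|A|+O(K^5)=mn'+O(K^5).$$
Let $n'x(r,a)$ be the number of these pairs which form an edge with the row $r$.

For each row $r$, the sum $n'\sum_ax(r,a)$ exceeds $n'$ by the number of its edges with both column and symbol in $Z$. There are $z_2z_3$ such edges in total. Also, if $r\notin Z$, then $x(r,a)=0$ unless $a=\varphi(r)$. Therefore
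$$\sum_{a\in A}x(r,a)=1+O(K^5/n),\qquad\sum_{r\in Z\cap R}x(r,a)=m-\mu_1(a)+O(K^5/n).\tag{3}$$

Join $r\in Z\cap R$ to $a\in A$ if $n'x(r,a)\ge\sqrt n$, in which case $\varphi(r)-a\in S_r$. When the sums in (3) are restricted to this bipartite graph, the errors over all its vertices total $O(K^4/\sqrt n)=o(1/K)$. So, if a component contains $h$ labels, then $mh$ is within $o(1/K)$ of an integer. Being a multiple of $1/|A|$, it is an integer.

Suppose $m$ is not an integer. Then each component has $h\ge2$ labels, and by connectivity its rows contribute at least $h-1\ge h/2$ to the sum in (2). So the rows contribute at least $|A|/2$ in total. So do the columns and the symbols, contradicting (2).

Hence $|A|$ divides $n$. In particular $|A|$ is odd, and $\sum_{a\in A}a=0$. By (3) and Hall's theorem, we can give each $r\in Z\cap R$ a neighbour $a(r)$ so that each label $a$ is used exactly $m-\mu_1(a)$ times. Then
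$$\sum_{r\in Z\cap R}(\varphi(r)-a(r))=\sum_{r\in R}\varphi(r)-m\sum_{a\in A}a=\sum_{r\in R}\varphi(r).$$
Adding the corresponding identities for the columns and symbols gives $\varphi(V(H))\in\Sigma$. ∎

*Proof of Theorem 1.4.* Let $c_0=\gamma/100$ and $K=8n^{c_0}$. Take $G$ from Theorem 3.5, and $A,\varphi$ from Lemma 3.7.

At least $n^4/2$ quadruples $(r_1,r_2,c_1,c_2)$ have all four of their edges in $G$. By Cauchy–Schwarz, they display at least $n^{4-c_0}/4$ different patterns of symbols $(s_{11},s_{12},s_{21},s_{22})$. Each pattern satisfies $\|s_{11}-s_{12}-s_{21}+s_{22}\|\le4$. Fixing the first three symbols suitably, we find a set $Q\subset V_3$ of at least $n^{1-c_0}/4$ symbols which are pairwise within 8.

A translation by a difference maps $Q$ onto at least $n/K$ symbols. If the images for two differences meet, then those differences are within 28. So a 28-separated family of differences has at most $K$ members. By B1 and B2, this gives $|A|\le K$.

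In a shortest sequence as in B3, the terms $w_0,w_2,w_4,\dots$ are 140-separated. So such a sequence has $O(K)=o(t)$ terms, and $\varphi$ is faithful.

Applying B2 to a most popular label shows that every label occurs at least $n/2K$ times on each class. Each vertex outside $G$ has at least $(1-2\eta)n$ spokes, so we can label it so that at least $n/2K$ of them have value 0.

Take $M$ from Lemma 8.1, and a reservoir $W$ avoiding it. Since $\eta n=o(n/K)$, we can extend $M$ by spokes of value 0 avoiding $W$ until every vertex outside $G$ is covered. The uncovered set is suitable for $W$ and has value 0. By B5 it is matchable, which gives a full transversal. ∎

## 9 Final remarks

**Small orders.** Theorem 1.2 needs some lower bound on $n$. Best, Hendrey, Wanless, Wilson and Wood [3] exhibit a Latin array of order 5 with six symbols and no full transversal.

**The remaining odd case.** By Theorem 1.2, a large Latin array of odd order with no full transversal must be a Latin square. By Theorem 1.4, it must have more than $n^{4+c_0}$ cuboctahedra. Our argument stops there for two reasons. Lemma 8.1 needs a small group, and a triple of value zero may have norm far larger than $t$. Both can occur for squares close to the table of a cyclic group, so these seem to be the natural next case.
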